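\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}

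\title{Sum-of-Squares, Amplitude Estimation, and a\\ Polylogarithmic Integrality Gap for Uniform Sparsest Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The second level of the sum-of-squares hierarchy approximates uniform sparsest cut within $O(\sqrt{\log n})$. We prove that no constant level improves this ratio by more than a polynomial: every constant level has integrality gap at least $(\log n)^{1/14-o(1)}$. The gap remains polylogarithmic up to level $(\log n)^{1/4-\eps}$, and it also holds for minimum bisection and balanced separator. The proof uses the polynomials of quantum amplitude estimation to define halfspace cuts under a pseudo-distribution that cannot read most of its variables. As a consequence, every polynomial-size semidefinite relaxation of the vertex-weighted problem has gap at least $(\log n)^{1/14-o(1)}$. All results are unconditional.
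\end{abstract}

\section{Introduction}

Given a graph $G=(V,E)$ on $n$ vertices, the uniform sparsest cut problem asks for
\[
 \Phi(G)=\min_{\emptyset\ne S\subsetneq V}\frac{|E(S,V\setminus S)|}{|S|\,|V\setminus S|}.
\]
Let $\Phi_t(G)\le\Phi(G)$ be the value of the sum-of-squares relaxation of level $t$, that is, of degree $2t$. Level $2$ implies the squared triangle inequalities, so it has the following guarantee.

\begin{theorem}[Arora--Rao--Vazirani \cite{ARV}]\label{thm:arv}
Every $n$-vertex graph satisfies $\Phi(G)\le O(\sqrt{\log n})\,\Phi_2(G)$.
\end{theorem}

This is still the best ratio known in polynomial time, and the higher levels are the obvious candidates for improving it.

\begin{question}\label{q:main}
How much better than $\sqrt{\log n}$ do the higher levels of sum-of-squares approximate uniform sparsest cut?
\end{question}

Steurer \cite{Steurer} conjectured that vectors of polynomially small average correlation contain large well-separated sets. Together with global correlation rounding \cite{BRS}, this would have given a constant ratio at level $n^{\eps}$. Ebrahimnejad and Oveis Gharan \cite{EO} disproved the conjecture. Their theorem rules out one method of rounding, but it does not give an integrality gap. Their vectors are scaled $0/1$ vectors, so their squared distances come from a true distribution over cuts.

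For the relaxation with triangle inequalities alone, the gap is nearly settled. After the work of Khot and Vishnoi \cite{KV} on general demands, the lower bound for uniform demands rose from $\Omega(\log\log n)$ \cite{DKSV} to $\exp(\Omega(\sqrt{\log\log n}))$ \cite{KM}, and recently to $\Omega(\sqrt{\log n}/(\log\log n)^3)$ \cite{OAIgap}. Slowly growing gaps survive the addition of some Sherali--Adams rounds \cite{RS}.

Much less is known for sum-of-squares. Low levels solve several of the standard gap instances \cite{BBHKSZ,OZ}. Guruswami, Sinop and Zhou \cite{GSZ} proved a gap of some constant greater than $1$ at a linear number of levels. A recent preprint \cite{OAIhard} shows that every constant ratio is NP-hard. Hence, unless $\mathrm P=\mathrm{NP}$, every fixed level has an unbounded gap, but that theorem gives no rate of growth. To our knowledge, it was open whether level $2$ already achieves the ratio $O(\log\log n)$.

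\subsection{Main results}

Our main result answers Question~\ref{q:main}, up to the exponent of $\log n$, for all levels up to $(\log n)^{1/4-\eps}$.

\begin{theorem}\label{thm:main}
For every $\eps>0$, every sufficiently large even $n$, and every integer $1\le t\le(\log n)^{1/4-\eps}$, there is a connected simple unweighted graph $G$ on $n$ vertices with
\[
 \Phi(G)\ \ge\ \frac{(t^{-4}\log n)^{1/14}}{(\log\log n)^3}\cdot\Phi_t(G).
\]
The pseudo-distribution that witnesses this gap satisfies the constraint that the cut is an exact bisection.
\end{theorem}

Thus the worst-case gap of every constant level $t\ge2$ is $(\log n)^{\Theta(1)}$. By the last sentence of the theorem, the lower bound also holds, up to a constant factor, for minimum bisection and balanced separator.

The theorem does not settle everything. We have no reason to think that $1/14$ is the true exponent. Level $n^{\eps}$, which Steurer's conjecture addressed, also remains open. Our construction is built on a constraint system with fewer than $\log n$ variables and cannot reach that level.

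A theorem of Lee, Raghavendra and Steurer \cite{LRS} extends the bound beyond sum-of-squares. In their model, a semidefinite relaxation is a linear space $\mathcal U$ of functions on $\{\pm1\}^n$. It certifies that a function is nonnegative by writing it as a sum of squares of members of $\mathcal U$. Up to a polynomial change of size, this covers all semidefinite extended formulations. For $y\in\{\pm1\}^n$, let $\cut_G(y)$ count the edges of $G$ that $y$ separates, and let $\sep_T(y)$ count the pairs in $T$ that $y$ separates.

\begin{theorem}\label{thm:sdp}
For every $A\ge1$ there is $\alpha=(\log n)^{1/14-o(1)}$ such that the following holds for all large $n$. For every linear space $\mathcal U$ of real functions on $\{\pm1\}^n$ with $\dim\mathcal U\le n^A$, there is a connected graph $G$ on a vertex set $T\subseteq[n]$ such that, for every $\lambda\ge\Phi(G)/\alpha$, the function $\cut_G-\lambda\sep_T$ is not a sum of squares of members of $\mathcal U$.
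\end{theorem}

Here the demands are uniform on $T$ and zero elsewhere, so Theorem~\ref{thm:sdp} is about sparsest cut with $0/1$ vertex weights.

\subsection{Proof idea and attribution}

The vertices of our graph are cells of Gaussian space $\R^m$, where $m<\log n$. The edges encode a system of parity constraints on a vector $x\in\{\pm1\}^m$. If $x$ satisfied the system, then the halfspace $\{s:\ip sx>0\}$ would give a sparse cut. The system is far from satisfiable, and we deduce that no balanced cut is sparse.

Sum-of-squares has a pseudo-solution $x$ of the system. The difficulty is that $\sgn\ip sx$ depends on all $m$ variables, so it is not defined under this pseudo-solution. We replace $\ip sx$ by a random estimate whose outcome probabilities are sums of squares of degree about $\sqrt m/\beta$, where $\beta$ is the precision. Amplitude estimation provides such an estimate. Its noise would cut too many of the short edges that encode the constraints. We therefore use several linked copies of the space. Each copy with short edges reads the coordinates along those edges exactly, and estimates only the contribution of other coordinates.

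The pseudo-solution is the construction of Grigoriev \cite{Grigoriev} and Schoenebeck \cite{Schoenebeck}. Transferring such solutions through reductions follows Tulsiani \cite{Tulsiani}. The estimator is that of Brassard, H{\o}yer, Mosca and Tapp \cite{BHMT}, and the connection between quantum queries and sums of squares is studied in \cite{KLW}. The semigroup argument is in the style of Ledoux \cite{Ledoux}. As we recall it, the construction of \cite{OAIgap} also controls the gradient of a smoothed cut through several cell decompositions of one Euclidean space, and we claim no novelty for that idea. The proof of Theorem~\ref{thm:main} is self-contained and needs no background in quantum computing.

\section{Preliminaries}

For a vector $s$ and a set $I$ of coordinates, $s_I$ denotes $s$ with the coordinates outside $I$ set to zero. The norm $\norm{\cdot}$ is Euclidean. Until Section~\ref{sec:sdp}, all constants in $O(\cdot)$ are absolute.

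\subsection{Sum-of-Squares}

Every real function on $\{\pm1\}^V$ is a unique linear combination of the monomials $y^S=\prod_{v\in S}y_v$, and this defines its degree.

\begin{definition}
A {\bf level-$t$ pseudo-expectation} is a linear functional $\pE$ on the real functions on $\{\pm1\}^V$ such that $\pE1=1$ and $\pE P^2\ge0$ whenever $\deg P\le t$. It is {\bf balanced} if $\pE[P\sum_vy_v]=0$ for all $P$.
\end{definition}

We define $\Phi_t(G)$ as the infimum of $\pE\cut_G/\pE\sep_V$ over level-$t$ pseudo-expectations with $\pE\sep_V>0$. Since $\sep_V(y)=(n^2-(\sum_vy_v)^2)/4$, a balanced pseudo-expectation has $\pE\sep_V=n^2/4$. Applying positivity to $y^{S_1}\pm y^{S_2}$ shows that $|\pE y^S|\le1$ for $|S|\le2t$.

\subsection{Gaussian Space}

Let $s,s'$ be independent standard Gaussian vectors in $\R^m$, and write $\norm F_1=\E|F(s)|$. For bounded $F$ and $0<\theta\le\pi/2$, put
\[
 T_\theta F(s)=\E_{s'}F(s\cos\theta+s'\sin\theta).
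\]

\begin{lemma}[Gaussian Smoothing]\label{lem:gauss}
Let $F:\R^m\to[-1,1]$ be measurable.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item For every $L>0$, we have $\E\norm{\nabla T_\theta F}\le\theta^{-1}(L\norm F_1+e^{-L^2/2})$.
\item Suppose $F$ is $\{0,1\}$-valued and $0<\beta<\pi/2$. If $s,\tilde s$ are standard Gaussian vectors with correlation $\cos^2\beta$, then
\[
 \Var F\le\tfrac12\Pr[F(s)\ne F(\tilde s)]+2\int_\beta^{\pi/2}\E\norm{\nabla T_\theta F}\,d\theta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating the Gaussian kernel gives, for every unit vector $z$,
\[
 \ip z{\nabla T_\theta F(s)}=\cot\theta\cdot\E_{s'}\bigl[\ip z{s'}F(s\cos\theta+s'\sin\theta)\bigr].
\]
In particular $\norm{\nabla T_\theta F}\le\cot\theta$ everywhere. Splitting the expectation according to whether $|\ip z{s'}|\le L$ gives
\[
 \norm{\nabla T_\theta F(s)}\le\cot\theta\cdot\bigl(L\,T_\theta|F|(s)+e^{-L^2/2}\bigr).
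\]
Averaging over $s$ and using $\cot\theta\le1/\theta$ proves (i). For (ii), we have
\[
 \Var F-\tfrac12\Pr[F(s)\ne F(\tilde s)]=\Var T_\beta F
 =2\int_\beta^{\pi/2}\E\norm{\nabla T_\theta F}^2\tan\theta\,d\theta.
\]
The second equality follows from the Hermite expansion, because $\cos^{2j}\beta=2\int_\beta^{\pi/2}j\cos^{2j}\theta\tan\theta\,d\theta$ for $j\ge1$. Now bound one factor $\norm{\nabla T_\theta F}$ by $\cot\theta$.
\end{proof}

\subsection{Estimating a Linear Form}

The polynomials in the next lemma are the outcome probabilities of amplitude estimation \cite{BHMT}, with the nodes shifted to avoid zero.

\begin{lemma}[Low-Degree Estimator]\label{lem:est}
Let $\ell$ be a positive multiple of $4$. There are nonzero numbers $\lambda_j\in[-1,1]$ and real polynomials $p_j$ of degree less than $\ell$, indexed by $j\in\mathbb Z/\ell\mathbb Z$, with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
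\item For $u\in[-1,1]$, the numbers $p_j(u)$ form a probability distribution, and
\[ \sum_jp_j(u)|\lambda_j-u|=O(\ell^{-1}\log\ell). \]
\item We have $\lambda_{j+\ell/2}=-\lambda_j$ and $p_{j+\ell/2}(-u)=p_j(u)$.
\item If $u(x)=\sum_ic_ix_i$ with $\sum_i|c_i|\le1$, then $p_j(u(x))$ is a sum of squares of functions of degree at most $\ell$ on $\{\pm1\}^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta_j=(2j+1)\pi/\ell$ and $\lambda_j=\cos\theta_j$. This is nonzero because $4\mid\ell$. Define
\[
 K(\phi)=\Bigl|\frac1\ell\sum_{r=0}^{\ell-1}e^{\mathrm ir\phi}\Bigr|^2,
 \qquad p_j(\cos\theta)=\frac{K(\theta-\theta_j)+K(-\theta-\theta_j)}2.
\]
The functions $\cos r\theta$ and $\sin r\theta/\sin\theta$ are polynomials in $u=\cos\theta$ of degrees $r$ and $r-1$. Hence $K(\pm\theta-\theta_j)=|f_j(u)\pm\sin\theta\cdot q_j(u)|^2$, for complex polynomials $f_j,q_j$ of degrees at most $\ell-1$ and $\ell-2$. Therefore
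\[
 p_j(u)=|f_j(u)|^2+(1-u)(1+u)|q_j(u)|^2.
\]
This polynomial has degree less than $\ell$, since $K$ is a trigonometric polynomial of degree $\ell-1$. On the cube,
\[
 1\pm u(x)=\Bigl(1-\sum_i|c_i|\Bigr)+\sum_i\frac{|c_i|}2\bigl(1\pm\sgn(c_i)x_i\bigr)^2,
\]
which proves (iii). Replacing $\theta$ by $\theta+\pi$ proves (ii).

The nodes are equally spaced, so expanding $K$ gives $\sum_jK(\theta-\theta_j)=1$. Let $\phi_j\in[0,\pi]$ be the distance from $\theta$ to $\theta_j$ on the circle. Then $|\lambda_j-\cos\theta|\le\phi_j$ and $K(\theta-\theta_j)\le\min\{1,\pi^2/(\ell\phi_j)^2\}$. Summing over the nodes gives $\sum_jK(\theta-\theta_j)\phi_j=O(\ell^{-1}\log\ell)$. The same holds for $-\theta$, and (i) follows.
\end{proof}

\subsection{Block Systems}\label{sec:blocks}

Fix powers of two $g\ge4$ and $t\ge1$. Here $g$ is roughly the gap and $t$ is the level. Let $L$ be the least power of two with $L\ge200\log_2(gt)$, and set
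\begin{equation}\label{eq:params}
\begin{gathered}
 h=g^6t^2L^{14},\qquad k=g^2h,\qquad m=kh=g^{14}t^4L^{28},\\
 b=g^4tL^{10},\qquad \ell=bh,\qquad \beta=h^{-1/2}.
\end{gathered}
\end{equation}
Then $L\ge512$ and $\log_2m\le L$. We will use the identities
\begin{equation}\label{eq:ident}
 k=g\sqrt m,\qquad \frac km=\beta^2,\qquad \frac bh=\frac1{g^2tL^4},\qquad
 \frac{\sqrt m}b=\frac1{\beta L^3},\qquad \frac{L^2\sqrt m}\ell=\frac\beta L.
\end{equation}

Let $d=h/L$. Evaluate the polynomials of degree less than $d$ over $\F_k$ at all $k$ points, and apply a fixed nonzero $\F_2$-linear map $\F_k\to\F_2$ to each value. This gives a binary linear code $C$ of length $k$ and dimension at most $h$. Any $d$ coordinates of a random codeword are independent and uniform, so every nonzero dual codeword has weight greater than $d$. We write codewords as $\pm1$ vectors.

\begin{definition}
A {\bf block} is a $k$-set $B\subseteq[m]$ together with a coset $\Sigma_B\subseteq\{\pm1\}^B$ of $C$. A {\bf group} $U$ consists of $b$ disjoint blocks, and we also write $U$ for their union. A {\bf block system} is a list of $m^2$ groups.
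\end{definition}

A block represents the constraint that the restriction of $x$ to $B$ lies in $\Sigma_B$. Note that $|U|=bk<m/2$. We write $\E_U$ and $\E_B$ for uniform averages over all groups and all blocks, and $U(B)$ for the group of $B$. Part (ii) of the next lemma is the form of unsatisfiability that we need.

\begin{lemma}[Test Vectors]\label{lem:system}
There is a block system with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item Any two blocks share at most $g^2L$ coordinates.
\item For every $\xi\in\R^m$ there are vectors $z_B$ supported on $B$, depending measurably on $\xi$, such that
\[
 \E_B\ip{z_B}\xi\ge\frac g{20\sqrt L}\norm\xi,\qquad
 \max_{a\in\Sigma_B}|\ip a{z_B}|\le\sqrt m,\qquad
 \norm{z_B}\le\sqrt m,\qquad
 \norm{z_U}\le\frac{\sqrt m}b,
\]
where $z_U$ is the average of $z_B$ over the blocks of the group $U$.
\end{enumerate}
\end{lemma}

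\begin{proof}
Choose the groups independently. Each consists of $b$ uniformly random disjoint $k$-sets, with independent uniformly random cosets. Two blocks of different groups share at least $\omega=g^2L$ coordinates with probability at most
\[
 \binom k\omega(k/m)^\omega\le(e/L)^\omega\le2^{-16L}.
\]
There are at most $m^6\le2^{6L}$ pairs, so (i) fails with probability less than $1/2$.

Fix a nonzero $\zeta\in\{0,\pm1\}^m$ with support $J$, and let $j=|J|$. Call $B$ \emph{good} for $\zeta$ if $|\ip a{\zeta_B}|\le5\sqrt j$ for all $a\in\Sigma_B$. Fix $i\in J$ and condition on $i\in B$. By Markov's inequality, $j'=|J\cap B|-1$ is at most $4jk/m$ with probability at least $3/4$. Given the set $B$, the coset is obtained by multiplying $C$ by a uniformly random sign vector. By Hoeffding's inequality and a union bound, except with probability $2^h\cdot2e^{-2h}\le1/4$,
\[
 |\ip a{\zeta_{B\setminus\{i\}}}|\le2\sqrt{j'h}\qquad\text{for all }a\in\Sigma_B.
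\]
If both events hold, then $|\ip a{\zeta_B}|\le1+4\sqrt j$ because $kh=m$. So $B$ is good with conditional probability at least $1/2$.

It follows that the quantity $j^{-1}\sum_{B\text{ in }U}|J\cap B|\,\mathbf 1[B\text{ good}]$ has mean at least $bk/(2m)$. It lies in $[0,1]$, and it is independent across the $m^2$ groups. By a Chernoff bound,
\begin{equation}\label{eq:good}
 \E_B\bigl[|J\cap B|\,\mathbf 1[B\text{ good}]\bigr]\ge\frac{jk}{4m}
\end{equation}
except with probability $e^{-mbk/16}\le e^{-2m}$. There are fewer than $3^m$ choices of $\zeta$. So some block system satisfies (i), and also satisfies \eqref{eq:good} for every $\zeta$.

Now let $\xi\ne0$; for $\xi=0$ take $z_B=0$. Since $\sum_{j\le m}1/j\le L$, there is a $j$ such that the $j$ entries of $\xi$ largest in absolute value all have absolute value at least $\norm\xi/\sqrt{jL}$. Take the least such $j$ and break ties by index. Let $\zeta$ be the sign of $\xi$ on these entries and zero elsewhere, and put
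\[
 z_B=\frac{\sqrt m}{5\sqrt j}\,\zeta_B\,\mathbf 1[B\text{ good for }\zeta].
\]
The three upper bounds follow from the definition of a good block and the disjointness of the blocks in a group. By \eqref{eq:good},
\[
 \E_B\ip{z_B}\xi\ge\frac{\sqrt m}{5\sqrt j}\cdot\frac{\norm\xi}{\sqrt{jL}}\cdot\frac{jk}{4m}
 =\frac g{20\sqrt L}\norm\xi.\qedhere
\]
\end{proof}

Fix such a system. For each block choose an information set $I_B\subseteq B$, so that $|I_B|\le h$ and restriction is a bijection from $\Sigma_B$ to $\{\pm1\}^{I_B}$. For a group $U$, let $\rho_U(x)$ be obtained from $x\in\{\pm1\}^m$ as follows: on each block $B$ of $U$, replace $x$ by the member of $\Sigma_B$ that agrees with it on $I_B$. The map $\rho_U$ is idempotent. The coordinates of $\rho_U(x)$ in $U$ jointly depend on at most $bh=\ell$ coordinates of $x$.

\begin{lemma}[Pseudo-Solution]\label{lem:pseudo}
Let $D=4t\ell$. There is a level-$D$ pseudo-expectation $\pE_x$ on $\{\pm1\}^m$ such that $\pE_xP=\pE_x[P\circ\rho_U]$ for every group $U$ and every $P$ of degree at most $D$.
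\end{lemma}

\begin{proof}
We follow \cite{Grigoriev,Schoenebeck}. A \emph{check} of $B$ is a set $T\subseteq B$ for which $a^T$ is constant on $\Sigma_B$. Nonempty checks have more than $d$ elements. A \emph{derivation} $\mathbf T=(T_B)_B$ chooses one check for each block. Its length is the number of nonempty $T_B$. Its boundary $\partial\mathbf T$ is their symmetric difference, and its sign $\sigma(\mathbf T)$ is the product of the corresponding constants. Derivations form a group under blockwise symmetric difference, and $\partial$ and $\sigma$ are homomorphisms.

Let $r=4D/d=16tbL$, and consider a derivation of length $j\le2r$. In each nonempty check, the number of elements that lie in another of the $j$ blocks is at most
\[
 2r\cdot g^2L=32h/L^2\le d/2.
\]
Hence $|\partial\mathbf T|\ge jd/2$. In particular, such a derivation is trivial if its boundary is empty, and
\begin{equation}\label{eq:short}
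 \text{if the length is at most }2r\text{ and }|\partial\mathbf T|\le2D,\text{ then the length is at most }r.
\end{equation}
Call $S$ \emph{derivable} if $S=\partial\mathbf T$ for a derivation of length at most $r$. This derivation is unique. Put $\pE_xx^S=\sigma(\mathbf T)$ in that case, and $\pE_xx^S=0$ otherwise.

For sets of size at most $D$, write $S\sim S'$ if $S\triangle S'$ is derivable. By \eqref{eq:short} this is an equivalence relation. Choose a representative $S_0$ of each class, and put $e(S)=\pE_xx^{S\triangle S_0}$ for $S$ in that class. Then $\pE_xx^{S\triangle S'}$ equals $e(S)e(S')$ within a class, and it is zero between classes. So the moment matrix is positive semidefinite.

Finally, let $|S|\le D$ and let $U$ be a group. On $\Sigma_B$, each coordinate is a signed monomial in the coordinates of $I_B$. So there is a derivation $\mathbf T$, using only blocks of $U$, such that $S'=S\triangle\partial\mathbf T$ meets $U$ only in the information sets of these blocks. Then $\rho_U(x)^S=\sigma(\mathbf T)x^{S'}$ and $|S'|\le D+\ell\le2D$. The length of $\mathbf T$ is at most $b\le r$. By \eqref{eq:short}, $S$ is derivable exactly when $S'$ is, and in that case their signs differ by $\sigma(\mathbf T)$. Thus $\pE_xx^S=\pE_x\rho_U(x)^S$.
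\end{proof}

\section{Gaussian Cells and the Main Technical Theorem}

In this section we turn the block system into a weighted graph. For capacities $c_{uv}\ge0$, let $c(S)$ be the capacity of the cut $S$. We write $c(y)=\sum_{\{u,v\}}c_{uv}(1-y_uy_v)/2$ for the same quantity as a function on the cube.

\begin{theorem}\label{thm:tech}
There is an absolute constant $C_0$ for which the following holds. For $g,t,L,m$ as in Section~\ref{sec:blocks}, there are a set $V$ with $m\le|V|\le2^{4mL}$, capacities $0\le c_{uv}\le m$, a probability measure $\mu$ on $V$, and a fixed-point-free involution $v\mapsto-v$ preserving $\mu$, such that:
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item every $S\subseteq V$ satisfies
\[
 c(S)+1\ge\frac g{100\sqrt L}\,\mu(S)(1-\mu(S));
\]
\item there is a level-$t$ pseudo-expectation on $\{\pm1\}^V$ with $\pE c(y)\le C_0$ and $\pE[(y_v+y_{-v})P]=0$ for all $v$ and $P$.
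\end{enumerate}
\end{theorem}

\subsection{The Graph}

Let $\eta=m^{-2}$, and let $\Omega$ be the set of odd multiples of $\eta/2$ in $[-L,L]$. For $s\in\R^m$, let $\bar s$ be obtained by rounding each coordinate to the nearest point of $\Omega$. We ignore sets of measure zero. The open boxes on which $\bar s$ is constant form the {\bf grid}; the outer boxes are unbounded. For Gaussian $s$, the errors $s_i-\bar s_i$ are independent and symmetric, and
\begin{equation}\label{eq:round}
 \E(s_i-\bar s_i)^2\le\eta^2+\E\bigl[s_i^2\,\mathbf 1[|s_i|>L]\bigr]\le2\eta^2.
\end{equation}

With $\lambda_j$ from Lemma~\ref{lem:est}, define the set of thresholds
\[
 \Theta=\Bigl\{L\sqrt m\,\lambda_j+\frac q{\sqrt m}\ :\ j\in\mathbb Z/\ell\mathbb Z,\ \ q\in\tfrac\eta2\mathbb Z,\ \ |q|\le Lm\Bigr\}.
\]
It is symmetric and has at most $m^6$ elements. For a block $B$, cut $\R^B$ into open regions by the hyperplanes
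\[
 \{z:\ip az/\sqrt m=\tau\},\qquad a\in\Sigma_B,\quad\tau\in\Theta.
\]
A {\bf $B$-cell} is the product of such a region with a grid box in $\R^{[m]\setminus B}$. A {\bf wall} is a common $(m-1)$-dimensional face of two $B$-cells with the same grid box. Its unit normal is $\pm a/\sqrt k$ for some $a\in\Sigma_B$. Its {\bf area} is the surface integral over it of the standard Gaussian density of $\R^m$.

\paragraph{Vertices.} The set $V$ is the disjoint union of a \emph{root} copy of the grid, one copy of the grid for each group $U$, and the set of $B$-cells for each block $B$. The measure $\mu$ is Gaussian measure on the root copy and zero elsewhere. The involution is induced by $s\mapsto-s$ on each copy. It has no fixed point, because every cell lies on one side of some coordinate hyperplane.

An arrangement of $M$ hyperplanes in $\R^k$ has at most $(M+1)^k$ regions. Here this is at most $(2^hm^6+1)^k\le4^m$. Since $|\Omega|\le m^3$, we get
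\[
 m\le|V|\le(1+m^2+m^3)\,m^{3m}4^m\le2^{4mL}.
\]

\paragraph{Edges.} A set $S\subseteq V$ defines functions $F_0,F_U,F_B:\R^m\to\{0,1\}$, one for each copy. Each indicates whether the cell of that copy containing $s$ belongs to $S$. Let $\area_B(S)$ be the total area of the walls between a $B$-cell in $S$ and a $B$-cell outside $S$. Let $s,\tilde s$ be standard Gaussian vectors with correlation $\cos^2\beta$. We define $c(S)=c_1+c_2+c_3+c_4$, where
\begin{equation}\label{eq:cost}
\begin{aligned}
 c_1&=\beta^{-1}\Pr[F_0(s)\ne F_0(\tilde s)],\qquad&
 c_2&=\beta^{-1}\,\E_U\norm{F_0-F_U}_1,\\
 c_3&=m\,\E_B\norm{F_{U(B)}-F_B}_1,&
 c_4&=\beta^{-1}\,\E_B\area_B(S).
\end{aligned}
\end{equation}
This is the cut function of a weighted graph. In the first three terms, the capacity of a pair of cells is the stated factor times the probability of sampling that pair. In the last, it is $\beta^{-1}$ times the area of their wall, divided by the number of blocks. Each pair occurs in at most one term, and every capacity is at most $m$.

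\subsection{Balanced Cuts Are Expensive}

The walls control the derivatives of a smoothed cut along the test vectors.

\begin{lemma}[Wall Bound]\label{lem:wall}
Let $z(s)$ be a measurable vector field supported on the coordinates $B$. Suppose $|\ip a{z(s)}|\le\sqrt m$ for all $s$ and all $a\in\Sigma_B$. Then, for $0<\theta<\pi/2$,
\[
 \E_s\bigl|\ip{z(s)}{\nabla T_\theta F_B(s)}\bigr|\le\beta^{-1}\area_B(S).
\]
\end{lemma}

\begin{proof}
Let $M(s,\cdot)$ be the density of $s\cos\theta+s'\sin\theta$ given $s$. Then $T_\theta F_B(s)=\int F_B(v)M(s,v)\,dv$ and $\nabla_sM=-\cos\theta\,\nabla_vM$. Fix $s$, and apply the divergence theorem on each $B$-cell $R\in S$ with the constant vector $z=z(s)$. Writing $\nu$ for the outer unit normal, we obtain
\[
 \ip z{\nabla T_\theta F_B(s)}=-\cos\theta\sum_{R}\int_{\partial R}\ip z\nu\,M(s,v)\,d\mathcal H^{m-1}(v).
\]
The Gaussian decay of $M$ justifies this for unbounded cells. Faces that come from the grid box have normals orthogonal to $z$, and walls between two cells of $S$ cancel. On the remaining walls $|\ip z\nu|\le\sqrt{m/k}=\beta^{-1}$. Take absolute values and average over $s$. Since $\E_sM(s,v)$ is the standard Gaussian density at $v$, the result is at most $\beta^{-1}\area_B(S)$.
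\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}(i)]
Write $c=c(S)$ and fix $\theta$. For each $s$, apply Lemma~\ref{lem:system}(ii) to $\xi=\nabla T_\theta F_0(s)$. This gives vector fields $z_B(s)$ and $z_U(s)$ with
\begin{align*}
 \frac g{20\sqrt L}\norm{\nabla T_\theta F_0}
 \le\E_B\ip{z_B}{\nabla T_\theta F_0}
 ={}&\E_U\ip{z_U}{\nabla T_\theta(F_0-F_U)}\\
 &+\E_B\ip{z_B}{\nabla T_\theta(F_{U(B)}-F_B)}\\
 &+\E_B\ip{z_B}{\nabla T_\theta F_B}.
\end{align*}
Average over $s$. By Lemma~\ref{lem:wall}, the last term contributes at most $c_4$. By Lemma~\ref{lem:gauss}(i) and the bounds on $\norm{z_U}$ and $\norm{z_B}$, the first two terms contribute at most
\[
 \frac1\theta\Bigl(\frac{\sqrt m}b\,L\beta c_2+\sqrt m\,L\,\frac{c_3}m+2\sqrt m\,e^{-L^2/2}\Bigr)
 \le\frac{c_2+c_3+1}{\theta L^2}.
\]
Here we used \eqref{eq:ident} and $L^6\le m\le2^L$. Hence
\[
 \E\norm{\nabla T_\theta F_0}\le\frac{20\sqrt L}g\Bigl(c+\frac{c+1}{\theta L^2}\Bigr).
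\]
Substitute this into Lemma~\ref{lem:gauss}(ii). Since $\ln(\pi/(2\beta))\le L$ and $\beta\le1/g$,
\[
 \mu(S)(1-\mu(S))=\Var F_0
 \le\frac{\beta c}2+\frac{40\sqrt L}g\Bigl(\frac{\pi c}2+\frac{c+1}L\Bigr)
 \le\frac{100\sqrt L}g(c+1).\qedhere
\]
\end{proof}

\subsection{A Cheap Pseudo-Cut}

For each $x\in\{\pm1\}^m$ we define a true random cut $y\in\{\pm1\}^V$. Afterwards we replace $x$ by the pseudo-solution.

Let $W=(\Omega\cup\{0\})^m\setminus\{0\}$, and let $W^+$ contain one vector from each pair $\pm w$ in $W$. Put $u_w(x)=\ip wx/(Lm)$. The absolute values of its coefficients sum to at most $1$. Given $x$, draw independent indices $J_w$ for $w\in W^+$, with $\Pr[J_w=j]=p_j(u_w(x))$. Set
\[
 Y_w=L\sqrt m\,\lambda_{J_w},\qquad Y_{-w}=-Y_w.
\]
By Lemma~\ref{lem:est}(ii), the law of $(Y_w)_{w\in W}$ does not depend on the choice of $W^+$. By Lemma~\ref{lem:est}(i) and \eqref{eq:ident},
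\begin{equation}\label{eq:error}
 \E\bigl|Y_w-\ip wx/\sqrt m\bigr|=O(\beta/L)\qquad\text{for all }w\in W.
\end{equation}

Let $B$ be a block of the group $U$, and write $U^c=[m]\setminus U$. In the root copy, the copy of $U$ and the copy of $B$, give the cell containing $s$ the sign of
\begin{equation}\label{eq:labels}
\begin{aligned}
 Z_0(s)&=Y_{\bar s},\\
 Z_U(s)&=Y_{\bar s_{U^c}}+\ip{\bar s_U}{\rho_U(x)}/\sqrt m,\\
 Z_B(s)&=Y_{\bar s_{U^c}}+\ip{\bar s_{U\setminus B}+s_B}{\rho_U(x)}/\sqrt m,
\end{aligned}
\end{equation}
respectively. If $Z_U(s)=0$, use the sign of $Y_{\bar s_{U^c}}$, which is nonzero. Over a fixed grid box in $\R^{[m]\setminus B}$, the equation $Z_B=0$ is one of the hyperplanes of the arrangement. So $Z_B$ has a constant nonzero sign on each $B$-cell, and $y$ is well defined. We record two properties.
\begin{enumerate}[label=(\alph*),leftmargin=2.5em]
\item We always have $y_{-v}=-y_v$.
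\item Each $y_v$ is a function of one index $J_w$ and at most $\ell$ coordinates of $x$.
\end{enumerate}
With $\pE_x$ from Lemma~\ref{lem:pseudo}, define
\begin{equation}\label{eq:pE}
 \pE P=\pE_x\bigl[\,\E[P(y)\mid x]\,\bigr].
\end{equation}

\begin{lemma}[Positivity]\label{lem:positive}
The functional \eqref{eq:pE} is a level-$t$ pseudo-expectation.
\end{lemma}

\begin{proof}
It is linear and $\pE1=1$. Let $\deg P\le t$. By (b), $P(y)$ is a sum of terms, each depending on at most $t$ indices $J_w$ and at most $t\ell$ coordinates of $x$.

For $T\subseteq W^+$ and values $j_T$, define $P^T(x,j_T)$ by fixing $J_T=j_T$ and averaging over the other indices with the weights $p_j(u_w(x))$. At most $t$ of these averages affect any one term. So $P^T(\cdot,j_T)$ has degree at most $2t\ell$, and the same holds for
\[
 P_S(x,j_S)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}P^T(x,j_T).
\]
For fixed $x$, the functions $P_S$ are the Efron--Stein components of $P(y)$ with respect to the independent variables $J_w$. They are orthogonal, and they vanish when $|S|>t$. Thus, for every $x\in\{\pm1\}^m$,
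\[
 \E[P(y)^2\mid x]=\sum_{|S|\le t}\ \sum_{j_S}\Bigl(\prod_{w\in S}p_{j_w}(u_w(x))\Bigr)P_S(x,j_S)^2.
\]
By Lemma~\ref{lem:est}(iii), each product in parentheses is a sum of squares of functions of degree at most $t\ell$. So the right side is a sum of squares of functions of degree at most $3t\ell\le D$, and $\pE_x$ is nonnegative on it.
\end{proof}

Split \eqref{eq:cost} as $c=c_1+\E_Uc^U$, where
\[
 c^U=\beta^{-1}\norm{F_0-F_U}_1+\frac1b\sum_{B\text{ in }U}\Bigl(m\norm{F_U-F_B}_1+\beta^{-1}\area_B(S)\Bigr).
\]
We evaluate these quantities at $S=\{v:y_v=1\}$.

\begin{lemma}[Cost]\label{lem:cost}
The quantity $\E[c_1\mid x]$ has the same value for all $x$. For each group $U$, the quantity $\E[c^U\mid x]$ has the same value for all $x$ with $\rho_U(x)=x$. Both values are $O(1)$.
\end{lemma}

\begin{proof}
Fix $x$, and assume $\rho_U(x)=x$ whenever a group $U$ is involved. All probabilities are over the Gaussian vectors and the estimates $Y$, which are independent of each other.

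We begin with a general bound. Let $I\subseteq[m]$ have size at least $m/2$, and let $w=w(s)\in W$. Put
\[
 X=\ip{s_I}x/\sqrt m,\qquad e_1=\ip{\bar s_I-s_I}x/\sqrt m,\qquad e_2=Y_w-\ip wx/\sqrt m.
\]
The variable $X$ is Gaussian with variance in $[1/2,1]$. By \eqref{eq:round} and Chebyshev's inequality,
\[
 \Pr[|e_1|\ge|X|/4]\le\Pr[|X|\le4\beta]+2\eta^2/\beta^2=O(\beta).
\]
By \eqref{eq:error} and Markov's inequality, applied for each fixed $s$,
\[
 \Pr[|e_2|\ge|X|/4]\le\E\min\Bigl\{1,\frac{O(\beta/L)}{|X|}\Bigr\}
 =O\Bigl(\frac\beta L\log\frac L\beta\Bigr)=O(\beta).
\]
Together these give
\begin{equation}\label{eq:stable}
 \Pr\bigl[|e_1+e_2|\ge|X|/2\bigr]=O(\beta).
\end{equation}

\emph{Edges at the root copy.} Both $Z_0(s)$ and $Z_U(s)$ have the form $X+e_1+e_2$ with $I=[m]$. So each has the sign of $\ip sx$, except with probability $O(\beta)$. The signs of $\ip sx$ and $\ip{\tilde s}x$ differ with probability $\arccos(\cos^2\beta)/\pi=O(\beta)$. Hence $c_1$ and $\beta^{-1}\norm{F_0-F_U}_1$ have expectation $O(1)$.

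\emph{Edges between a group and its blocks.} Write
\[
 Z_B=Q+\ip{s_B}x/\sqrt m,\qquad Q=Y_{\bar s_{U^c}}+\ip{\bar s_{U\setminus B}}x/\sqrt m.
\]
The variable $Q$ is independent of $s_B$, so given $Q$ the variable $Z_B$ is Gaussian with variance $\beta^2$. By \eqref{eq:round}, $\E(Z_B-Z_U)^2\le2\eta^2\beta^2$. The two cells get different signs only if $|Z_B|\le|Z_B-Z_U|$. This has probability at most
\[
 \Pr[|Z_B|\le\beta/m]+\Pr[|Z_B-Z_U|\ge\beta/m]\le1/m+2\eta^2m^2=O(1/m).
\]
Hence $m\norm{F_U-F_B}_1$ has expectation $O(1)$.

\emph{Walls.} Fix $Y$ and a grid box in $\R^{[m]\setminus B}$. This fixes $Q$. The walls that are cut over this box make up the hyperplane $Z_B=0$, whose distance from the origin of $\R^B$ is $|Q|/\beta$. Therefore
\begin{equation}\label{eq:area}
 \E\bigl[\beta^{-1}\area_B(S)\bigr]=\beta^{-1}\,\E\,\varphi(Q/\beta),
\end{equation}
where $\varphi$ is the standard normal density. Now $Q=X+e_1+e_2$ with $I=[m]\setminus B$. By \eqref{eq:stable}, $\Pr[|Q|\le j\beta]=O(j\beta)$ for every $j\ge1$. So \eqref{eq:area} is at most $\sum_{j\ge1}\varphi(j-1)\,O(j)=O(1)$.

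\emph{Independence of $x$.} Let $\odot$ denote the coordinatewise product. Put $s^*=s\odot x$, $\tilde s^*=\tilde s\odot x$ and $Y^*_w=Y_{w\odot x}$. The law of $Y_w$ depends only on $\ip wx$, so the joint law of $(s^*,\tilde s^*,Y^*)$ does not depend on $x$. Rounding commutes with sign changes. Therefore, when $\rho_U(x)=x$, the quantities in \eqref{eq:labels}, the tie rule and $Q$ are fixed functions of $(s^*,Y^*)$. For $Z_0$ this holds for every $x$, and likewise $Z_0(\tilde s)$ is a fixed function of $(\tilde s^*,Y^*)$. Each expected cost above is determined by the joint law of these quantities, so it does not depend on $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}(ii)]
Use the pseudo-expectation of Lemma~\ref{lem:positive}. Property (a) gives $\pE[(y_v+y_{-v})P]=0$. Since $\E[c_1\mid x]$ is a constant function of $x$, we have $\pE c_1=O(1)$.

For a group $U$, put $\Psi(x)=\E[c^U\mid x]$. The function $c^U$ is quadratic in $y$, so property (b) gives $\deg\Psi\le4\ell\le D$. By Lemma~\ref{lem:pseudo},
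\[
 \pE c^U=\pE_x\Psi=\pE_x[\Psi\circ\rho_U].
\]
Because $\rho_U$ is idempotent, Lemma~\ref{lem:cost} shows that $\Psi\circ\rho_U$ is a constant function with value $O(1)$. Averaging over $U$ completes the proof.
\end{proof}

\section{Proof of the Main Result}

It remains to remove the additive $1$ from Theorem~\ref{thm:tech}(i), and then to remove the weights. For the first step we discard the weight of a small set of vertices.

\begin{lemma}[Trimming]\label{lem:trim}
Let $\Gamma\ge32$. Suppose that $c(S)+1\ge\Gamma\mu(S)(1-\mu(S))$ for all $S$. Then there is a measure $\mu'\le\mu$, preserved by the involution, such that $\mu'(V)\ge1/2$ and
\[
 c(S)\ge\Gamma\mu'(S)/8\qquad\text{whenever }\mu(S)\le1/2.
\]
\end{lemma}

\begin{proof}
Let $A$ maximize $\Gamma\mu(A)/8-c(A)$ among sets with $\mu(A)\le3/4$. Comparing with the empty set gives $\Gamma\mu(A)/8\ge c(A)\ge\Gamma\mu(A)/4-1$. Hence $\mu(A)\le8/\Gamma\le1/4$. If $\mu(S)\le1/2$, then $S\cup A$ is also a candidate, and so
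\[
 \Gamma\mu(S\setminus A)/8\le c(S\cup A)-c(A)\le c(S).
\]
Let $\mu'$ be the restriction of $\mu$ to the complement of $A\cup(-A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g$ be the largest power of two that is at most
\[
 (t^{-4}\log n)^{1/14}(\log\log n)^{-9/4}.
\]
For large $n$ we have $g\ge(\log n)^{\eps/4}$. Apply Theorem~\ref{thm:tech} with this $g$, and with $t$ rounded up to a power of two. Then $L=O(\log\log n)$ and $mL=O(g^{14}t^4L^{29})=o(\log n)$. Put $N=|V|$ and $\Gamma=g/(100\sqrt L)$. For large $n$ we have $N^8\le n$ and $32\le\Gamma\le N$. Let $\mu'$ be given by Lemma~\ref{lem:trim}.

Both $n$ and $N$ are even. Give each $v\in V$ an initial size $N^4$. Divide the remaining $n-N^5$ among the pairs $\{v,-v\}$ in proportion to $\mu'$, and round. This gives integers $n_v=n_{-v}$ with sum $n$ such that
\[
 N^4\le n_v\le N^4+1+2n\mu'(v).
\]
To build $G$, replace each $v$ by a clique of size $n_v$. Between the cliques of any $u\ne v$, place a matching with $\lfloor N^2c_{uv}\rfloor+1$ edges. The matching fits because $c_{uv}\le m\le N$. The graph is simple and connected.

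Consider a nontrivial cut of $G$ with $e$ edges. If it splits a clique, then $e\ge N^4-1\ge\Gamma N^2$, and its sparsity is at least $\Gamma N^2/n^2$. Otherwise one of its sides $X$ is the union of the cliques of a set $S$ with $\mu(S)\le1/2$. In that case $e\ge1$ and $e\ge N^2c(S)\ge N^2\Gamma\mu'(S)/8$. Using $\Gamma N^7\le n$, we get
\[
 |X|\le2N^5+2n\mu'(S)\le e\Bigl(2N^5+\frac{16n}{\Gamma N^2}\Bigr)\le\frac{18\,en}{\Gamma N^2}.
\]
The two cases together give $\Phi(G)\ge\Gamma N^2/(18n^2)$.

Give every vertex in the clique of $v$ the sign $y_v$. This turns the pseudo-expectation of Theorem~\ref{thm:tech}(ii) into a level-$t$ pseudo-expectation for $G$. It is balanced because $n_v=n_{-v}$. Since $0\le\pE(1-y_uy_v)/2\le1$,
\[
 \pE\cut_G\le N^2\,\pE c(y)+N^2\le(C_0+1)N^2.
\]
Hence $\Phi_t(G)\le4(C_0+1)N^2/n^2$. The ratio of the two bounds is
\[
 \frac\Gamma{72(C_0+1)}=\Omega\Bigl((t^{-4}\log n)^{1/14}(\log\log n)^{-11/4}\Bigr),
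\]
which exceeds the stated gap for large $n$.
\end{proof}

\section{General Semidefinite Relaxations}\label{sec:sdp}

In this section we deduce Theorem~\ref{thm:sdp}. The {\bf psd rank} of a nonnegative matrix $M$ is the least $r$ such that $M_{ij}=\tr(A_iB_j)$ for some $r\times r$ positive semidefinite matrices $A_i,B_j$. A {\bf degree-$d$ pseudo-density} is a function $H$ on the cube with $\E H=1$ and $\E[HP^2]\ge0$ for all $P$ of degree at most $d/2$. Here expectations are uniform.

\begin{theorem}[Lee--Raghavendra--Steurer {\cite[Theorem 3.8]{LRS}}]\label{thm:lrs}
There is an absolute constant $c_0>0$ with the following property. Let $f:\{\pm1\}^{n_0}\to[0,1]$ and $0<\gamma\le1$. Suppose that a degree-$d$ pseudo-density $H$ satisfies $\E[Hf]<-\gamma$. For $n\ge2n_0$, let $M(T,y)=f(y|_T)$, where $T$ ranges over the $n_0$-subsets of $[n]$ and $y$ over $\{\pm1\}^n$. Then the psd rank of $M$ is at least
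\[
 \Bigl(\frac{c_0\gamma n}{d\,n_0^2\norm H_\infty\log n}\Bigr)^{d/4}
 \Bigl(\frac\gamma{\norm H_\infty}\Bigr)^{3/2}\sqrt{\E f}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
Let $t=\lceil4A\rceil+4$. Let $n_0$ be the largest even integer that is at most $n^\delta$, where $\delta>0$ is a small constant depending on $t$. Theorem~\ref{thm:main} gives a connected graph $G$ on $[n_0]$ and a balanced level-$t$ pseudo-expectation with
\[
 \pE\cut_G\le\frac{\Phi(G)}{2\alpha}\cdot\frac{n_0^2}4,\qquad\alpha=(\log n)^{1/14-o(1)}.
\]
Put $f=n_0^{-2}(\cut_G-\alpha^{-1}\Phi(G)\sep_{[n_0]})$. For large $n$ we have $\alpha\ge2$, so $\cut_G/(2n_0^2)\le f\le1$. Connectivity gives $\Phi(G)\ge n_0^{-2}$. Hence
\[
 \pE f\le-\Phi(G)/(8\alpha)<-n_0^{-3},\qquad\E f\ge n_0^{-3}.
\]
The function $H(y)=\sum_{|S|\le2t}\pE[y^S]\,y^S$ is a degree-$2t$ pseudo-density with $\E[Hf]=\pE f$ and $\norm H_\infty\le(n_0+1)^{2t}$. By Theorem~\ref{thm:lrs}, the psd rank of $M$ is at least $n^{t/2-O(\delta t^2)-o(1)}$. This is at least $n^{A+1}$ if $\delta$ is small enough and $n$ is large.

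Suppose that the conclusion fails for $\mathcal U$. Then, for every $T$, the copy of $G$ on $T$ has a certificate for some $\lambda\ge\Phi(G)/\alpha$. Enlarge $\mathcal U$ by the linear functions. Since $\sep_T$ is a sum of squares of linear functions, every $f(y|_T)$ is a sum of squares from the enlarged space. Let $\psi(y)$ be the vector of values of a basis of that space. Then $M(T,y)=\tr(Q_T\,\psi(y)\psi(y)^{\mathsf T})$ for positive semidefinite matrices $Q_T$. So $M$ has psd rank at most $n^A+n<n^{A+1}$, a contradiction.
\end{proof}

\begin{thebibliography}{BBH{$^+$}12}

\bibitem[ARV09]{ARV}
S. Arora, S. Rao, and U. Vazirani.
Expander flows, geometric embeddings and graph partitioning.
\emph{Journal of the ACM}, 56(2), 2009.

\bibitem[BBH{$^+$}12]{BBHKSZ}
B. Barak, F. Brand\~ao, A. Harrow, J. Kelner, D. Steurer, and Y. Zhou.
Hypercontractivity, sum-of-squares proofs, and their applications.
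In \emph{STOC}, 2012.

\bibitem[BHMT02]{BHMT}
G. Brassard, P. H{\o}yer, M. Mosca, and A. Tapp.
Quantum amplitude amplification and estimation.
\emph{Contemporary Mathematics}, 305, 2002.

\bibitem[BRS11]{BRS}
B. Barak, P. Raghavendra, and D. Steurer.
Rounding semidefinite programming hierarchies via global correlation.
In \emph{FOCS}, 2011.

\bibitem[DKSV06]{DKSV}
N. Devanur, S. Khot, R. Saket, and N. Vishnoi.
Integrality gaps for sparsest cut and minimum linear arrangement problems.
In \emph{STOC}, 2006.

\bibitem[EO26]{EO}
F. Ebrahimnejad and S. Oveis Gharan.
High-dimensional expanders, the sparsest cut problem, and Steurer's conjecture.
arXiv:2606.00292, 2026.

\bibitem[Gri01]{Grigoriev}
D. Grigoriev.
Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity.
\emph{Theoretical Computer Science}, 259, 2001.

\bibitem[GSZ14]{GSZ}
V. Guruswami, A. K. Sinop, and Y. Zhou.
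Constant factor Lasserre integrality gaps for graph partitioning problems.
\emph{SIAM Journal on Optimization}, 24(4), 2014.

\bibitem[KLW15]{KLW}
J. Kaniewski, T. Lee, and R. de Wolf.
Query complexity in expectation.
In \emph{ICALP}, 2015.

\bibitem[KM13]{KM}
D. Kane and R. Meka.
A PRG for Lipschitz functions of polynomials with applications to sparsest cut.
In \emph{STOC}, 2013.

\bibitem[KV15]{KV}
S. Khot and N. Vishnoi.
The unique games conjecture, integrality gap for cut problems and embeddability of negative-type metrics into $\ell_1$.
\emph{Journal of the ACM}, 62(1), 2015.

\bibitem[Led94]{Ledoux}
M. Ledoux.
Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space.
\emph{Bulletin des Sciences Math\'ematiques}, 118, 1994.

\bibitem[LRS15]{LRS}
J. R. Lee, P. Raghavendra, and D. Steurer.
Lower bounds on the size of semidefinite programming relaxations.
In \emph{STOC}, 2015. Full version: arXiv:1411.6317.

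\bibitem[Ope26a]{OAIhard}
OpenAI.
Constant-factor hardness of uniform sparsest cut.
Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem[Ope26b]{OAIgap}
OpenAI.
Near-square-root logarithmic integrality gaps for uniform sparsest cut.
Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem[OZ13]{OZ}
R. O'Donnell and Y. Zhou.
Approximability and proof complexity.
In \emph{SODA}, 2013.

\bibitem[RS09]{RS}
P. Raghavendra and D. Steurer.
Integrality gaps for strong SDP relaxations of unique games.
In \emph{FOCS}, 2009.

\bibitem[Sch08]{Schoenebeck}
G. Schoenebeck.
Linear level Lasserre lower bounds for certain $k$-CSPs.
In \emph{FOCS}, 2008.

\bibitem[Ste10]{Steurer}
D. Steurer.
\emph{On the Complexity of Unique Games and Graph Expansion}.
PhD thesis, Princeton University, 2010.

\bibitem[Tul09]{Tulsiani}
M. Tulsiani.
CSP gaps and reductions in the Lasserre hierarchy.
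In \emph{STOC}, 2009.

\end{thebibliography}

\end{document}
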